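# The skinning diameter is bounded in terms of the boundary alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a compact hyperbolic 3-manifold whose totally geodesic boundary has a collar of depth $d\ge0$. We prove that its skinning map has diameter at most $A(1+d)^2e^{-2d}$, where $A$ depends only on $\chi(\partial M)$. The case $d=0$ is Minsky's uniform bounded diameter conjecture for these manifolds.

## 1. Introduction

Let $M$ be a compact orientable hyperbolic 3-manifold with nonempty, possibly disconnected, totally geodesic boundary $Y$. Let $\mathcal T$ be the Teichmüller space of $\partial M$, with the Teichmüller metric $d_{\mathcal T}$ (the maximum over components). We identify each marked conformal structure with its mirror image.

A point $X\in\mathcal T$ determines a convex cocompact structure $M^X$. Its boundary covers are quasifuchsian, with conformal boundaries $X$ and $\sigma_M(X)$. This defines the skinning map $\sigma_M:\mathcal T\to\mathcal T$, which fixes $Y$.

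Thurston's Bounded Image Theorem says that $\sigma_M(\mathcal T)$ is bounded. Minsky conjectured a bound depending only on the topology of $\partial M$; see [BKM] and [LZ, Conjecture 1.1]. The best previous results are the following.

* Kent and Minsky [KM], improving on Kent [K], bound the diameter by $Ae^{-d}$ when $Y$ has a collar of depth $d\ge T$. Both $A$ and $T$ depend on $\chi(Y)$ and on the injectivity radius of $Y$.
* Bromberg, Kent and Minsky [BKM] bound the image of an $\epsilon$-thick Teichmüller ray from $Y$ in terms of $\epsilon$ and the genus.
* Luo and Zhang [LZ] prove the analogue of the conjecture for reflection groups.

**Theorem 1.** *For every $m$ there is $A=A(m)$ such that, if $|\chi(Y)|\le m$ and $Y$ has a collar of depth $d\ge0$ in $M$, then*
$$d_{\mathcal T}(\sigma_M(X),Y)\le A(1+d)^2e^{-2d}\qquad\text{for all }X\in\mathcal T.$$

Taking $d=0$ proves the conjecture as stated in [BKM]. Compared with [KM], the theorem removes the injectivity radius hypothesis, removes the threshold $T$, and doubles the exponential rate. The constant $A$ is not effective, and we do not treat manifolds with cusps.

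**Outline.** Let $Z=\sigma_M(X)$. We approximate the point of the Bers slice of $Z$ given by $X$ with a *uniformly* quasifuchsian group (§4). We replace the end of $M^X$ by the end of that group (§§5–6), and perturb the resulting metric to a hyperbolic one (§2). This produces $X''$ such that both $X''$ and $\sigma_M(X'')$ are boundedly close to $Z$. Uniform contraction (§3) then forces $Z$ to be boundedly close to $Y$. The decay in $d$ is proved in §7.

The idea of gluing and then perturbing comes from [KM]. Here we must do both with no deep collar and no lower bound on injectivity radius.

**Conventions.** Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $m$ and on radii that have been fixed. In §2 they depend on the parameter $\kappa$ instead of $m$. For a quadratic differential $\varphi$, $|\varphi|$ is its pointwise hyperbolic norm. On a hyperbolic surface $Z$, put $\ell_Z=\min(1,\operatorname{inj}_Z)$.

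For a Beltrami coefficient $\mu$ on the lower half-plane, let $f^\mu$ be a quasiconformal map of the sphere with that coefficient, conformal on the upper half-plane $\mathbb U$. Let $\beta(\mu)=Sf^\mu|_{\mathbb U}$ be its Schwarzian. Call a differential *univalent* if it is the Schwarzian of a univalent map. Such a differential has norm at most $3/2$.

Besides standard facts, we use the following results.

**(A) Bers density.** For a torsion-free Fuchsian group $G$ of finite coarea, every univalent $G$-invariant differential is a uniform limit of differentials $\beta(\mu)$ with $\mu$ $G$-invariant. This follows from the Ending Lamination Theorem [BCM] together with [O]; see also [Br].

**(B) Least area planes** [S]. Every smooth Jordan curve in $\hat{\mathbb C}$ is spanned by a properly embedded plane in $\mathbb H^3$ all of whose compact subdisks have least area. Here *spanned* means that the plane has the curve as its limit set and separates the two complementary disks.

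**(C) Short loops** (Thurston; see [C]). Every point of the convex core of a quasifuchsian manifold with $|\chi|\le m$ lies on an essential loop of length at most $L(m)$.

**(D) Extensions.** A $K$-quasiconformal conjugacy of Kleinian groups extends to an equivariant $K^{3/2}$-bilipschitz map of $\mathbb H^3$ [M2, Corollary B.23]. A quasisymmetric conjugacy of Fuchsian groups has an equivariant quasiconformal extension, with dilatation controlled by the quasisymmetry constant [DE].

**(E) Topological rigidity** [J]. A homotopy equivalence from the acylindrical manifold $M$ to a compact orientable irreducible 3-manifold is homotopic to a homeomorphism.

## 2. Perturbing almost hyperbolic metrics

We need a version of the theorems of Tian and Hamenstädt–Jäckel [HJ] that allows curvature error of a fixed small size arbitrarily deep in the thin part. The weighted norms, and the distinction between two kinds of collapse, follow [HJ]. Flattening a Cartan connection by iteration is an idea of Min-Oo and Ruh [MR].

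In this section $N$ is a complete oriented Riemannian 3-manifold with sectional curvatures in $[-2,-1/2]$ and positive injectivity radius.

### Collapsed tubes

Put
$$v(x)=\operatorname{vol}B(x,1),\qquad \ell(x)=\min\Big\{1,\ \inf_{1\ne\gamma\in\pi_1N}\ \sup_{y\in B(\tilde x,1)}\operatorname{dist}(y,\gamma y)\Big\}.$$
The Bishop–Gromov inequality and the bound $e^{\sqrt2\,t}$ on the growth of Jacobi fields give
$$v(y)\lesssim e^{C\operatorname{dist}(x,y)}v(x),\qquad \ell(y)\lesssim e^{\frac32\operatorname{dist}(x,y)}\ell(x).\tag{2.1}$$
They also show that using a fixed radius smaller than $1$ changes $v$ and $\ell$ by bounded factors.

Consider an embedded tube of radius $R$ and curvature $-1$ about a geodesic of complex length $\lambda$. Let $\lambda_1,\lambda_2$ be a basis of $\mathbb Z\lambda+2\pi i\mathbb Z$ realizing its successive minima. Call the tube *collapsed* if $R\ge2$ and $e^R|\lambda_2|\le1$. Its boundary then has bounded diameter. Call $N$ *$\kappa$-admissible* if $v\ge\kappa\ell$ outside a finite disjoint union of collapsed tubes.

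**Lemma 2.** *Suppose $N$ is assembled from pieces of convex cocompact hyperbolic manifolds $N_j$, with the metrics unchanged outside a relatively compact gluing region. Suppose $v\ge\kappa_0\ell$ on that region, whether computed in $N$ or in the $N_j$. Then $N$ is $\kappa$-admissible, with $\kappa$ depending only on $\kappa_0$.*

*Proof.* In a Margulis tube of $N_j$, at distance $r$ from the core, counting lattice points gives
$$\ell\asymp\min(1,e^r|\lambda_1|),\qquad v/\ell\asymp\min(1,e^r|\lambda_2|).$$
In the thick part, $v\asymp\ell\asymp1$. For a small constant $\kappa_1$, take those tubes $\{e^r|\lambda_2|\le\kappa_1\}$ that have radius at least $2$. Then $v/\ell\lesssim\kappa_1$ on them and $v/\ell\gtrsim\kappa_1$ off them.

By (2.1), $v/\ell$ is bounded below within distance $10$ of the gluing region, both in $N$ and in $N_j$. So for small $\kappa_1$ the tubes avoid this neighbourhood. Outside it, $v$ and $\ell$ are unchanged by the gluing. Keep the tubes that survive in $N$. ∎

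### The Cartan connection

Let $E=TN\otimes\mathbb C$, with the complex bilinear cross product as bracket. It is a bundle of Lie algebras isomorphic to $\mathfrak{sl}_2\mathbb C$. Define a connection $A$ by
$$\nabla^A_Xs=\nabla_Xs+iX\times s.$$
Its curvature $F$ is the difference between the curvature tensor of $N$ and that of constant curvature $-1$. Where $N$ is hyperbolic, $E$ is the usual flat bundle of Killing fields.

For an $E$-valued form $u$, put $u^\#(x)=\sup_{B(x,1)}|u|$.

**Theorem 3.** *There is $\varepsilon_0(\kappa)>0$ with the following property. Let $N$ be $\kappa$-admissible, let $F$ have compact support, and suppose*
$$\varepsilon:=\Big(\int_N(F^\#)^2/\ell\Big)^{1/2}\le\varepsilon_0.$$
*Then there is a continuous one-form $\alpha$ such that $A+\alpha$ is flat, $\|\alpha\|_\infty\lesssim\varepsilon$, and $\alpha^\#\in L^2$. The developing map of $A+\alpha$ gives a $(1+O(\varepsilon))$-bilipschitz $C^1$ diffeomorphism from $N$ to a complete hyperbolic manifold.*

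*If moreover $0<\theta\le1/4$ and $\varepsilon\le\varepsilon_0\theta^3$, then*
$$|\alpha(x)|^2\lesssim\frac{\theta^{-3}}{v(x)}\int_Ne^{-2(1-\theta)\operatorname{dist}(x,y)}F^\#(y)^2\,dy.\tag{2.2}$$

For a $(1-\theta)$-Lipschitz function $\psi$ that is bounded above, write $\|u\|_\psi=\|e^\psi u^\#\|_{L^2}$. Clearly
$$|u(x)|^2\,v(x)\,e^{2\psi(x)}\lesssim\|u\|_\psi^2.\tag{2.3}$$
For $h\ge0$ on $N$ and fixed $r$, unfolding to the universal cover gives
$$\int_N\Big(\int_{B(\tilde x,r)}h\Big)dx\asymp\int_Nh.\tag{2.4}$$
In particular, changing the radius in the definition of $u^\#$ gives an equivalent norm.

**Lemma 4.** *The operator $D=d_A+d_A^*$ is invertible on $L^2$, and $\|D^{-1}f\|_\psi\lesssim\theta^{-1}\|f\|_\psi$.*

*Proof.* We use the Matsushima–Murakami computation [MM]. In an oriented orthonormal frame let $K_j=ie_j\times$, and let $c_j$ be exterior plus interior multiplication by $e_j$. Then $D=D_\nabla+S$, where $D_\nabla=d_\nabla+d_\nabla^*$ and $S=\sum c_jK_j$.

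The Hermitian endomorphism $S$ is parallel and anticommutes with the symbol of $D_\nabla$. Hence $D^2=D_\nabla^2+S^2$. We have $\sum K_j^2=2$, and $[K_1,K_2]=iK_3$ cyclically. So $S^2=2+\omega S$, where $\omega=ic_1c_2c_3$ is an involution commuting with $S$. The eigenvalues of $S$ therefore lie in $\{\pm1,\pm2\}$, and $\|Du\|_{L^2}\ge\|u\|_{L^2}$. Since $N$ is complete, $D$ is self-adjoint, and hence invertible.

Applying the same inequality to $e^\psi u$ gives $\theta\|e^\psi u\|_{L^2}\le\|e^\psi Du\|_{L^2}$. The universal cover has bounded curvature and infinite injectivity radius, so elliptic regularity gives
$$u^\#(x)\lesssim\|u\|_{L^2(B(\tilde x,2))}+\sup_{B(\tilde x,2)}|Du|.$$
Square this and integrate against $e^{2\psi}$, using (2.4). ∎

In a collapsed tube, (2.3) gives no uniform pointwise bound. We therefore replace the solution there by an exact deformation of the tube. Use cylindrical coordinates $(r,\vartheta,z)$. Let $\zeta$ be the parallel section of $E$ corresponding to $\partial_z$, so that $i\zeta$ corresponds to $\partial_\vartheta$. Put $\xi=\zeta\,dz$. Then
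$$|\zeta|^2=\cosh2r,\qquad|\xi|\asymp1,\qquad d_A\xi=0,\qquad[\xi\wedge\xi]=0.$$
So $A+\tau\xi$ is flat for every $\tau\in\mathbb C$.

**Lemma 5.** *Let $U$ be a collapsed tube of radius $R$, with outer shell $U'=\{R-1\le r\le R\}$. For every smooth $E$-valued one-form $a$ on $U$ there is a smooth $\tilde a$, equal to $a$ near $\partial U$ and to some $\tau\xi$ on $U\setminus U'$, such that*
$$\sup_U|\tilde a|\lesssim\sup_{U'}|a|,\qquad\sup_U|d_A\tilde a|\lesssim\mathcal E:=\sup_{U'}|d_Aa|+\frac1{\operatorname{vol}U}\int_U|d_Aa|.$$

*Proof.* It suffices to find on $U'$ a decomposition
$$a=\tau\xi+d_As+e,\qquad|\tau|+|s|\lesssim\sup_{U'}|a|,\qquad|e|\lesssim\mathcal E.\tag{2.5}$$
Indeed, let $\chi(r)$ be a cutoff equal to $1$ near $U\setminus U'$ and to $0$ near $\partial U$. Set $\tilde a=(1-\chi)a+\chi\tau\xi-s\,d\chi$. Then $d_A\tilde a=(1-\chi)d_Aa-d\chi\wedge e$.

*Reduction to invariant forms.* The Killing field $k=\lambda_j\zeta$ generates a circle action $\phi_t$ of period one on $E$-valued forms. This action preserves norms and commutes with $d_A$. Its generator $\mathcal L$ satisfies
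$$L:=d_Ai_k+i_kd_A=\mathcal L+\operatorname{ad}k.$$
On forms with zero average, $\mathcal L^{-1}=\int_0^1t\phi_t^*\,dt$ has norm at most $1/2$ for the sup norm on $U'$. Also $|\operatorname{ad}k|\le e^R|\lambda_j|\le1$. So on such forms $L$ has an inverse of norm at most $1$, commuting with $d_A$. If $a_0$ is $a$ minus its average, then
$$a_0=d_A(i_kL^{-1}a_0)+i_kL^{-1}d_Aa_0.$$
This has the form (2.5). Averaging does not increase $\mathcal E$. Doing this for $j=1,2$, we may assume that $a$ is invariant under the whole torus.

*Invariant forms.* Fix $x_0\in\partial U$. At $x_0$ put $n=\zeta/|\zeta|$, $p=a(\partial_z)/|\zeta|$ and $q=a(\partial_\vartheta)/|\zeta|$. For an invariant section $s$ we have $\nabla^A_{\partial_z}s=[\zeta,s]$ and $\nabla^A_{\partial_\vartheta}s=i[\zeta,s]$. Evaluating $d_Aa(\partial_z,\partial_\vartheta)$ therefore gives
$$|[n,q-ip]|\lesssim\mathcal E.$$
Let a dot denote the complex bilinear inner product. Stokes' theorem for the scalar form $\zeta\cdot a$ on a meridian disk gives
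$$|n\cdot q|\lesssim e^{-2R}\int_0^Re^r\sinh r\,|d_Aa|\,dr\lesssim\mathcal E.$$

The map $\operatorname{ad}n$ has kernel $\mathbb Cn$ and image $\{y:n\cdot y=0\}$, and its nonzero singular values equal $1$. So we can choose first $s_0$ and then $\tau$, both of size $O(|p|+|q|)$, such that
$$q=i[n,s_0]+O(\mathcal E),\qquad p=[n,s_0]+\tau n+O(\mathcal E).$$
Let $s$ be the invariant section on $U'$ with $s(x_0)=s_0$ and $\nabla^A_{\partial_r}s=a(\partial_r)$. Then $e=a-\tau\xi-d_As$ has no radial component, is $O(\mathcal E)$ on $\partial U$, and satisfies $d_Ae=d_Aa$. Radial integration gives (2.5). ∎

We also need a weighted form of this lemma. The normalized volume of $U$ has radial density $O(e^{-2(R-r)})$. Hence the mean of $e^{\pm2(\psi-\psi(x_0))}$ over $U$ is $O(\theta^{-1})$. Also, $U'$ has bounded diameter and volume comparable to that of $U$. Apply Lemma 5 in each tube of a disjoint union $\mathcal U$ of collapsed tubes. Cauchy–Schwarz gives
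$$\|\tilde a\|_\psi\lesssim\theta^{-1/2}\|a\|_\psi,\qquad\|1_{\mathcal U}\,d_A\tilde a\|_\psi\lesssim\theta^{-1}\|1_{\mathcal U}\,d_Aa\|_\psi.\tag{2.6}$$

*Proof of Theorem 3.* Define $\psi_*$ by
$$e^{2\psi_*(x)}=\sup_y\,e^{-\frac32\operatorname{dist}(x,y)}/\ell(y).$$
It is $\frac34$-Lipschitz, and $e^{2\psi_*}\asymp1/\ell$ by (2.1). Thus $\|F\|_{\psi_*}\asymp\varepsilon$. By admissibility and (2.3), $\|F\|_\infty\lesssim\varepsilon$.

Let $\mathcal U_k$ be obtained from the given collapsed tubes by decreasing each radius by $k$ and discarding tubes whose radius falls below $2$. Starting from $\alpha_0=0$, we construct smooth forms $\alpha_k$ that are constant multiples of $\xi$ on each tube of $\mathcal U_k$. The curvature $F_k$ of $A+\alpha_k$ then vanishes on $\mathcal U_k$.

Write $u=D^{-1}F_k=a+b$, with $a$ of degree one and $b$ of degree three. Put $f=F_k-d_Aa=d_A^*b$, which lies in $L^2$. We have $d_A^2=[F\wedge\cdot\,]$, and the Bianchi identity reads $d_AF_k=-[\alpha_k\wedge F_k]$. Hence
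$$|Df|\lesssim|\alpha_k||F_k|+|F||u|.$$
Two applications of Lemma 4 give
$$\|a\|_\psi\lesssim\theta^{-1}\|F_k\|_\psi,\qquad\|f\|_\psi\lesssim\theta^{-2}(\varepsilon+\|\alpha_k\|_\infty)\|F_k\|_\psi.$$

Modify $a$ on $\mathcal U_k$ by Lemma 5, and set $\alpha_{k+1}=\alpha_k-\tilde a$. This has the required form on $\mathcal U_{k+1}$, and
$$F_{k+1}=(F_k-d_A\tilde a)-[\alpha_k\wedge\tilde a]+\tfrac12[\tilde a\wedge\tilde a].$$
Off $\mathcal U_k$ the first term equals $f$. On $\mathcal U_k$ we have $d_Aa=-f$. So (2.6) yields
$$\|\tilde a\|_\psi\lesssim\theta^{-3/2}\|F_k\|_\psi,\qquad\|F_{k+1}\|_\psi\lesssim\theta^{-3}\big(\varepsilon+\|\alpha_k\|_\infty+\|\tilde a\|_\infty\big)\|F_k\|_\psi.\tag{2.7}$$

Points outside $\mathcal U_k$, and points of its outer shells, lie within distance $k+2$ of the region where $v\ge\kappa\ell$. By (2.1), (2.3) and Lemma 5, there is therefore $C\ge1$ with
$$\|\tilde a\|_\infty\le C^{k+1}\|F_k\|_{\psi_*}.$$
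For small $\varepsilon_0$, induction using (2.7) with $\psi=\psi_*$ now gives
$$\|F_k\|_{\psi_*}\le(2C)^{-k}\|F\|_{\psi_*},\qquad\|\alpha_{k+1}-\alpha_k\|_\infty\lesssim2^{-k}\varepsilon.$$
So $\alpha_k\to\alpha$ uniformly and in $\|\cdot\|_{\psi_*}$, while $F_k\to0$ locally uniformly. Radially parallel frames for $A+\alpha_k$ converge in $C^1$ to parallel frames for $A+\alpha$. Thus $A+\alpha$ is flat.

The derivative of the developing map $\tilde N\to\mathbb H^3$ is an isometry composed with $\mathrm{id}+\operatorname{Im}\alpha$. Since $N$ is complete, this map is a $(1+O(\varepsilon))$-bilipschitz diffeomorphism.

Finally, take $\psi=-(1-\theta)\operatorname{dist}(x,\cdot)$. If $\varepsilon\le\varepsilon_0\theta^3$, then (2.7) gives $\|F_k\|_\psi\le2^{-k}\|F\|_\psi$, and so $\|\alpha\|_\psi\lesssim\theta^{-3/2}\|F\|_\psi$. Now (2.3) gives (2.2). ∎

## 3. Separation and contraction

Write $M^X=\mathbb H^3/\Gamma$. The components $\Omega_i$ of the domain of discontinuity are quasidisks with disjoint closures, because $\Gamma$ is quasiconformally conjugate to the group of $M^Y$. Let $H_i$ be the stabilizer of $\Omega_i$. Then $H_i\cap H_j=1$ for $i\ne j$.

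Put $\Omega_i^*=\hat{\mathbb C}\setminus\overline{\Omega_i}$, with its hyperbolic metric. The quotients $\Omega_i^*/H_i$, one for each $\Gamma$-orbit, form $Z=\sigma_M(X)$. Let $C_i\subset\mathbb H^3$ be the convex hull of $\overline{\Omega_i}$, and let $\mathcal N_r$ denote an $r$-neighbourhood.

**Lemma 6.** *For $i\ne j$, the convex set $I=\mathcal N_2(C_i)\cap\mathcal N_2(C_j)$ has diameter $O(1)$.*

*Proof.* **Step 1: $I$ is uniformly thick.** The convex hull of $\overline{\Omega_i^*}$ contains $C_j$. It covers $\mathbb H^3$ together with $C_i$, and it meets $C_i$ in the hull of $\partial\Omega_i$. So each $x\in I$ lies within distance $2$ of the hull of $\partial\Omega_i$, and likewise of $\partial\Omega_j$.

By (C), there are nontrivial $h_i\in H_i$ and $h_j\in H_j$ moving $x$ at most $L'=L(m)+4$. They have different axes. If some $\gamma\ne1$ moved $x$ sufficiently little, a power of $\gamma$ would move all of $B(x,L')$ less than the Margulis constant. Both $h_i$ and $h_j$ would then preserve the axis of $\gamma$, which is impossible. So every nontrivial element of $\Gamma$ moves $x$ at least some $\epsilon=\epsilon(m)$, which we take smaller than the Margulis constant.

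**Step 2: an $\epsilon$-thick point $x$ lies in $O(1)$ of the sets $C_k$.** The pleated surface $\partial C_k/H_k$ is hyperbolic, of area at most $2\pi m$. Unfolding as in (2.4) gives, for fixed $r$,
$$\operatorname{vol}\big(\mathcal N_r(\partial C_k)/H_k\big)\lesssim1.\tag{3.1}$$
Consider the locally finite sum
$$u=\sum_k\min\{1,(2-\operatorname{dist}(\cdot,C_k))_+\}.$$
It descends to $M^X$ and equals $1$ far out in each end. By (3.1), $\int_{M^X}|\nabla u|\lesssim1$.

The $\epsilon$-thick part of $M^X$ is connected. Join $x$ to a point far out in an end by a chain of distinct balls of radius $\epsilon/2$, centred on a maximal $\epsilon/8$-separated subset of the thick part, with consecutive centres at most $\epsilon/4$ apart. These balls have bounded overlap. By the Poincaré inequality, the means of $u$ on the first and last balls differ by $O(\int|\nabla u|)$. On the first ball, $u\ge\#\{k:x\in C_k\}$. This proves the claim.

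**Step 3: $I$ is near $\partial C_i$ and $\partial C_j$.** Suppose $x\in I$ and $B(x,nL')\subset C_i$. Then $x$ lies in the distinct sets $h_j^{-t}C_i$ for $0\le t\le n$. Step 2 bounds $n$. So $x$ is boundedly close to $\partial C_i$, and likewise to $\partial C_j$.

**Step 4.** By (3.1) and Steps 1 and 3, the images of $I$ in $\mathbb H^3/H_i$ and $\mathbb H^3/H_j$ are covered by boundedly many balls of radius $\epsilon/8$. Suppose $I$ contained a very long segment. Two points $x,y$ on it, at distance at least $1$, would lie in a common ball in both quotients. Then $hx$ and $h'x$ are within $\epsilon/4$ of $y$ for some $h\in H_i$ and $h'\in H_j$. Thickness forces $h=h'$, so $h=1$. This contradicts $\operatorname{dist}(x,y)\ge1$. ∎

**Proposition 7.** *There is $r_0=r_0(m)\ge1$ such that, for $i\ne j$, some smooth Jordan curve divides the sphere into closed disks $\Delta\subset\Omega_i^*$ and $\Delta'\subset\Omega_j^*$, each of diameter less than $r_0$ in the respective hyperbolic metric.*

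*Proof.* Normalize so that $\infty\in\Omega_i$ and $\Omega_j$ has Euclidean diameter $1$. Let $a\in\overline{\Omega_j}$ and $b\in\overline{\Omega_i}$ realize the Euclidean distance $t$ between these sets. Choose $a'\in\overline{\Omega_j}$ with $|a-a'|\ge1/2$.

If $t$ is small, the vertical segment above $a$ between heights $t$ and $1/4$ lies within distance $2$ of both geodesics $(a,a')$ and $(b,\infty)$. Lemma 6 therefore gives $t\ge t_0(m)>0$.

Choose a smooth Jordan curve separating the two sets, at distance between $t_0/3$ and $t_0/2$ from $\Omega_j$. It is connected, and it is covered by boundedly many disks of radius $t_0/6$ centred on it. The doubles of these disks lie in $\Omega_i^*\cap\Omega_j^*$. So the curve has bounded diameter in both hyperbolic metrics, and so do the disks it bounds. ∎

The next result is McMullen's [M1]. Its uniformity in $M$ is observed in [BKM]. We include a proof, by geometric limits as in [M1].

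**Proposition 8.** *The map $\sigma_M$ is $c$-Lipschitz for some $c=c(m)<1$.*

We use the following coordinates here and later. For $w\in\Omega^*=\Omega_i^*$, choose a Möbius coordinate in which a Riemann map from the unit disk to $\Omega^*$, centred at $w$, has the form $z+O(z^3)$. These *$w$-coordinates* are unique up to rotation. Univalent maps with this normalization form a compact family.

*Proof.* The derivative of $\sigma_M$ restricts a $\Gamma$-invariant Beltrami differential to the domains $\Omega_i^*$. If the proposition fails, there are groups $\Gamma_n$, invariant differentials $|\mu_n|\le1$, holomorphic quadratic differentials $\varphi_n$ of mass one on $Z_n$, and positive numbers $\epsilon_n\to0$, such that
$$\int_{Z_n}(|\varphi_n|-\operatorname{Re}\mu_n\varphi_n)\le\epsilon_n.$$
By Fubini's theorem there are points $w_n$ with
$$\int_{\Omega^*}e^{-2\operatorname{dist}(w_n,\cdot)}\Big(|\varphi_n|+\epsilon_n^{-1}(|\varphi_n|-\operatorname{Re}\mu_n\varphi_n)\Big)\lesssim|\varphi_n|(w_n).$$
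Work in $w_n$-coordinates and pass to a subsequence. The Riemann maps converge to a univalent map, with image $U$. The differentials $\varphi_n/|\varphi_n|(w_n)$ converge on $U$ to some $\varphi$ with $\varphi(0)\ne0$. Moreover $\mu_n\to\bar\varphi/|\varphi|$ in $L^1_{\rm loc}(U)$.

The limit sets have area zero. So the weak maximal inequality gives points $z_n\to0$ in the domains of discontinuity such that the means of $|\mu_n-\bar\varphi/|\varphi||$ over all small disks centred at $z_n$ tend uniformly to zero. Let $\Omega_{j_n}$ be the component containing $z_n$, and let $t_n$ be its spherical diameter. By Proposition 7, these components stay in a compact subset of $U$. By (C), after taking a power, some $\gamma_n\in H_{j_n}$ moves the point at height $t_n$ above $z_n$ a distance between $1$ and $O(1)$.

Suppose $t_n\to0$. Rescale by $1/t_n$ about $z_n$. A subsequence of $\gamma_n$ converges to a nontrivial Möbius map that preserves a constant line field, and so fixes $\infty$. But the fixed points of the rescaled $\gamma_n$ are bounded, a contradiction.

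Otherwise, a subsequence of $\gamma_n$ converges to a nontrivial map whose fixed points lie in $U$. Elements of $H_i$ moving $w_n$ a distance between $1$ and $O(1)$ subconverge to a nontrivial map with no fixed point in $U$. By the Margulis argument in Step 1 above, a geometric limit $\Gamma_\infty$ is discrete and torsion-free. It is nonelementary and its limit set meets $U$. So some loxodromic element has a fixed point in $U$ at which $\varphi\ne0$.

A weak limit of $\mu_n$ is $\Gamma_\infty$-invariant, and it is continuous and nonzero at that fixed point. In a coordinate linearizing the loxodromic element, iteration shows that it is a nonzero constant. Then $\Gamma_\infty$ fixes $\infty$, a contradiction. ∎

## 4. Quadratic differentials on thin surfaces

Let $Z_n$ be closed hyperbolic surfaces of fixed genus. After passing to a subsequence, a system of geodesics is pinched, and the complementary pieces converge to finite-area surfaces. For any choice of base frames, the Fuchsian groups subconverge geometrically to one of the following:

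1. the lattice uniformizing one of the pieces;
2. a one-parameter hyperbolic group, if the base points stay near a pinching geodesic;
3. a one-parameter parabolic group, in all other cases.

In case 2 the invariant holomorphic quadratic differentials on $\mathbb U$ are, after conjugation, $a\,dz^2/z^2$. In case 3 they are $a\,dz^2$, and the only bounded one is zero.

**Lemma 9.** *If $|\chi(Z)|\le m$ and $\varphi$ is a holomorphic quadratic differential on $Z$, then for fixed $r$,*
$$\int_Z\Big(\sup_{B(w,r)}|\varphi|\Big)^2\frac{dA(w)}{\ell_Z(w)}\lesssim\|\varphi\|_\infty^2.$$

*Proof.* Let $Z^0$ be the union of the thick part and the core geodesics of the thin collars. There is a constant $R$ such that $|\varphi|(w)\le\frac12\sup_{B(w,R)}|\varphi|$ whenever $\operatorname{dist}(w,Z^0)\ge R$. Otherwise a normalized limit would be a nonzero bounded differential in case 3.

Hence $|\varphi|(w)\le2\cdot2^{-\operatorname{dist}(w,Z^0)/R}\|\varphi\|_\infty$. In a collar, $dA/\ell_Z$ is comparable to the product of arclength across the collar and a probability measure around it. So each collar contributes $O(\|\varphi\|_\infty^2)$, as does the thick part. ∎

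**Lemma 10 (uniform density).** *For every $\delta>0$ there is $k=k(m,\delta)<1$ with the following property. If $|\chi(Z)|\le m$ and $\varphi$ is a univalent differential on $Z$, then some invariant $\mu$ satisfies $\|\mu\|_\infty\le k$ and $\|\beta(\mu)-\varphi\|_\infty<\delta$.*

*Proof.* We may assume $Z$ is connected. Suppose $(Z_n,\varphi_n)$ admits no such $\mu$ of norm at most $1-1/n$. Pass to a subsequence as above. Choose base frames for each piece and each pinching geodesic, and arrange that $\varphi_n$ converges at each of them. The limits are univalent.

Each limit is within $\delta/2$ of some $\beta(\mu)$, where $\mu$ is smooth, has norm less than $1$, and is invariant under the limit group. In case 1 this is (A).

In case 2 the limit is $\frac12(1-s^2)\,dz^2/z^2$. This is the Schwarzian of $z^s$, or of $\log z$ if $s=0$. With a suitable sign of $s$, univalence means $|s-1|\le1$. Perturb $s$ so that $|s-1|<1$. In logarithmic coordinates, extend $z^s$ to the lower half-plane by
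$$t+i(\pi+y)\longmapsto s(t+i\pi)+i(2-s)y,\qquad0\le y\le\pi.$$
This extension is quasiconformal, since $\operatorname{Re}(2/s)>1$. Its coefficient is invariant under dilations.

Now transplant these finitely many coefficients to the mirror image of $Z_n$. Use almost isometric embeddings of slowly exhausting compact subsets of the pieces, and slowly growing neighbourhoods of the pinching geodesics. Extend by zero. The resulting $\mu_n$ have norms bounded away from $1$, and converge pointwise to the chosen coefficient at each base frame. Hence $\beta(\mu_n)$ converges there to the corresponding $\beta(\mu)$.

Consider points where $|\beta(\mu_n)-\varphi_n|$ is maximal. Along a subsequence, either they stay near one of the base points, or we are in case 3 and the maximum tends to zero. Thus $\limsup\|\beta(\mu_n)-\varphi_n\|_\infty\le\delta/2$, a contradiction. ∎

## 5. Caps

The convex cores of the boundary covers need not embed in $M^X$. We cut instead along least area planes spanning curves at infinity, a device suggested by Gabai's work [G].

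Let $\Delta\subset\hat{\mathbb C}$ be a smooth closed disk. A *cap* over $\Delta$ is the compact region of $\overline{\mathbb H^3}$ between $\Delta$ and a plane spanning $\partial\Delta$ as in (B). It lies in the convex hull of $\Delta$. Möbius maps take caps to caps.

Every component of the intersection of two distinct least area planes is noncompact. Indeed, a compact component would contain a simple closed curve. Exchanging the two disks it bounds would produce a least area disk with a crease, which is impossible (the Meeks–Yau argument). It follows that **caps over disjoint disks are disjoint**. Passing to the complementary cap shows that caps over strictly nested disks are strictly nested.

**Lemma 11.** *Take a locally finite family of smooth properly embedded planes in $\mathbb R^3$ such that all components of pairwise intersections are noncompact. Then every component of the complement of their union is simply connected.*

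*Proof.* Given a loop in the complement, choose a singular spanning disk meeting as few of the planes as possible. Suppose it meets a plane $\Pi$, and make it transverse to $\Pi$. Remove from $\Pi$ all the planes that the disk misses. The removed set has no compact component, so every remaining component of $\Pi$ is simply connected.

Replace the subdisks bounded by the outermost preimage circles of $\Pi$ with singular disks in these components, and push them slightly off $\Pi$. The new disk meets fewer planes, a contradiction. ∎

Fix $i$ and suppress it from the notation. For $w\in\Omega^*$ and $r>0$, let $T(w,r)$ be the union of all caps over disks contained in the hyperbolic ball $B(w,r)\subset\Omega^*$. Put
$$V(r)=\bigcup_{w\in\Omega^*}T(w,r).$$
By nesting, these sets are open in $\overline{\mathbb H^3}$, and $V(r)$ is $H$-invariant.

Stereographic projection in $w$-coordinates identifies $\overline{\mathbb H^3}$ with the closed Euclidean unit ball. Let $o_w$ be its centre. For $w$ and $w'$ at bounded distance, the changes of coordinates form a bounded family of Möbius maps.

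**Lemma 12.** *Fix $r>0$.*

*(a) If $T(w,r)$ meets $T(w',r')$, then $\operatorname{dist}(w,w')<r+r'$.*

*(b) In $w$-coordinates, $T(w,r+1)$ contains a Euclidean neighbourhood of $T(w,r)$ in the closed ball, of radius depending only on $r$.*

*(c) The set $T(w,r)\setminus V(1)$ lies within bounded hyperbolic distance of $o_w$.*

*(d) For $i\ne j$ there are points $w_{ij}\in\Omega_i^*$ such that $T_i(w_{ij},r_0)\cup T_j(w_{ji},r_0)=\overline{\mathbb H^3}$.*

*Proof.* Part (a) follows from disjointness of caps. Part (d) follows from Proposition 7 and (B).

For (b), fix a normalized univalent map $h$. Choose caps over the image under $h$ of the closed ball of radius $r+\frac13$, and over the complement of the image of the open ball of radius $r+\frac23$. These caps are disjoint compact sets. For all normalized maps near $h$, the first contains $T(w,r)$ and the second contains the complement of $T(w,r+1)$. Compactness of the family gives (b).

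For (c), compactness shows that $V(1)$ contains half-balls of definite Euclidean size about all points of $\overline{B(w,r)}$. The part of the convex hull of $\overline{B(w,r)}$ outside these half-balls is at bounded distance from $o_w$. ∎

By (b) and Euclidean mollification, there are smooth functions $b_{w,r}:\overline{\mathbb H^3}\to[0,1]$ that equal $1$ on $T(w,r+1)$ and vanish off $T(w,r+2)$. They are equivariant, measurable in $w$, and have bounded derivatives of each order in $w$-coordinates. For $x\in T(w_0,r)$, the measure
$$b_{w,r}(x)\,dA(w)\tag{5.1}$$
has density $1$ on $B(w_0,1)$ and is carried by $B(w_0,2r+2)$.

Put $s=r_0+8$. We obtain two smooth equivariant objects from (5.1).

* With $r=r_0+1$, a suitable function of the total mass gives a cutoff $\chi$ that equals $1$ on $V(r_0+1)$ and $0$ off $V(r_0+3)$.
* With $r=3s+3$, the centre of mass in the hyperboloid model of $\Omega^*$ gives a map $\pi:V(3s+3)\to\Omega^*$.

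On $T(w,3s+3)$, both have bounded derivatives in $w$-coordinates, and $\pi$ stays boundedly close to $w$. In particular, $\pi$ has bounded derivative in the hyperbolic metric.

## 6. Replacing the ends

**Proposition 13.** *There is $K=K(m)$ such that, for every $Z\in\sigma_M(\mathcal T)$, some $X''\in\mathcal T$ satisfies*
$$d_{\mathcal T}(X'',Z)\le K,\qquad d_{\mathcal T}(\sigma_M(X''),Z)\le K.$$

*Proof.* Let $Z=\sigma_M(X)$. We make each construction for one index $i$ in each $\Gamma$-orbit, and transport it by $\Gamma$.

Let $\delta>0$ be small. Apply Lemma 10 to the Schwarzian of the Riemann map $\mathbb U\to\Omega^*$. We obtain a quasifuchsian group $H'\cong H$, conjugate to the Fuchsian group by $f^\mu$ with $\|\mu\|_\infty\le k(m,\delta)$. We also obtain an equivariant conformal map
$$f:\Omega^*\to f^\mu(\mathbb U),\qquad\|Sf\|_\infty<\delta.$$
The constants in Steps 1–3 do not depend on $\delta$ or $k$.

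**Step 1: an embedding of $V(s)$.** Let $O_w$ be the Möbius map with the same 2-jet as $f$ at $w$. As in Epstein's construction, define an equivariant map
$$J(x)=O_{\pi(x)}(x),\qquad x\in V(3s+3).$$
Use $w$-coordinates, and normalize the target so that $O_w$ is the identity. The logarithmic derivative of $w'\mapsto O_{w'}$ is linear in $Sf(w')$. Compactness of the normalized Riemann maps and Cauchy's estimates therefore give, for a fixed radius $R$,
$$\|J-\mathrm{id}\|_{C^3(T(w,3s+3))}\lesssim\sup_{B(w,R)}|Sf|\le\delta.\tag{6.1}$$
Likewise, $f$ is $O(\delta)$-close to the identity on $\overline{B(w,s+1)}$.

We claim that $J$ is injective on $V(s)$ when $\delta$ is small. Suppose $J(x)=J(x')$, with $x\in T(w,s)$ and $x'\in T(w',s)$. The point $J(x)$ lies in a cap over a disk contained in
$$O_{\pi(x)}B(w,s)\subset f(B(w,s+1)),$$
and similarly for $x'$. Caps over disjoint disks are disjoint, and $f$ is injective. Hence $\operatorname{dist}(w,w')<2s+2$, and both points lie in $T(w,3s+2)$.

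By (6.1), $x$ and $x'$ are $O(\delta)$ apart. By Lemma 12(b), the Euclidean segment between them lies in $T(w,3s+3)$. The $C^1$ bound in (6.1) now gives $x=x'$.

Thus $J$ restricts to an orientation-preserving open embedding $V(s)\cap\mathbb H^3\to\mathbb H^3$.

**Step 2: surgery.** From now on we intersect all sets with $\mathbb H^3$. Choose a $1$-dense subset of $\Omega^*$ consisting of finitely many $H$-orbits. For its points $w$, choose caps over $\overline{B(w,r_0+5)}$ equivariantly. Their union $W$ is connected, and
$$V(r_0+4)\subset W\subset V(r_0+6).$$

The caps and their images under $J$ form locally finite families. This is because they lie in the convex hulls of disks whose spherical diameters tend to zero. Since $J$ is injective and preserves the sphere at infinity, both families of bounding planes satisfy the hypothesis of Lemma 11. So every component of
$$P=\mathbb H^3\setminus W\qquad\text{and of}\qquad P'=\mathbb H^3\setminus J(W)$$
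is simply connected.

The set $W/H$ is semianalytic, and its frontier is compact by Lemma 12(c). Replace $W$ by a small invariant regular neighbourhood inside $V(r_0+7)$. This makes $W$ a manifold with boundary without changing the homotopy types of $P$ and $P'$. Since $W$ is connected and $\mathbb H^3$ is simply connected, each component of $P$ or $P'$ has connected boundary.

By Lemma 12(d), the sets $\mathbb H^3\setminus V_i(r_0)$ are pairwise disjoint. They are locally finite, since each lies within a fixed distance of $C_i$. Form a manifold $\hat N$ by removing every $P_i$ from $\mathbb H^3$ and gluing in $P_i'$ by $J_i$.

Both $\mathbb H^3$ and $\hat N$ arise from $\bigcap_iW_i$ by attaching one simply connected piece to each boundary component. Van Kampen's theorem gives them the same fundamental group. So $\hat N$ is connected and simply connected, and $N'=\hat N/\Gamma$ has fundamental group $\Gamma$.

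The set $(\bigcap_iW_i)/\Gamma$ is compact. The set $J(W)/H'$ is closed and noncompact, has compact frontier, and lies in the quotient of the convex hull of $f(\Omega^*)$. So, outside a compact set, $N'$ consists of the ends of the manifolds $\mathbb H^3/H'$ opposite to $Z$.

**Step 3: the metric.** Put
$$\Sigma=V(r_0+8)\setminus V(r_0),\qquad\Sigma^0=V(r_0+7)\setminus V(r_0+1).$$
Using $J$ on $\Sigma\cap P$, regard the disjoint sets $\Sigma_i$ as subsets of $\hat N$. Give $\Sigma$ the metric $\chi g+(1-\chi)J^*g$, where $g$ is the hyperbolic metric. This matches the given hyperbolic metrics elsewhere, and defines a complete metric on $N'$.

By (6.1) and Lemma 12(c), after enlarging $R$, the curvature error satisfies
$$|F(x)|\lesssim\sup_{B(\pi(x),R)}|Sf|\qquad(x\in\Sigma).\tag{6.2}$$
It vanishes off the sets $\Sigma_i^0$.

We claim that, in each of $M^X$, $\mathbb H^3/H'$ and $N'$,
$$v(x)\gtrsim\ell_Z(\pi(x))\asymp\ell(x)\qquad(x\in\Sigma^0).\tag{6.3}$$
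By Lemma 12(b), $\Sigma$ contains a ball of definite radius $\eta$ about $x$ in each of the three universal covers. Put $w=\pi(x)$.

An element $\gamma$ moving $x$ less than $\eta$ belongs to $H$, since the $\Sigma_i$ are disjoint. It satisfies $\operatorname{dist}(w,\gamma w)\lesssim\operatorname{dist}(x,\gamma x)$. There are therefore $O(1/\ell_Z(w))$ such elements. This gives the lower bounds for both $v(x)$ and $\ell(x)$.

Conversely, a nonelliptic isometry of the disk moving its centre by $t\le1$ is $O(t)$-close to the identity. So an element of $H$ moving $w$ by $t$ is $O(t)$-close to the identity in $w$-coordinates. Since $x$ is boundedly close to $o_w$, we get $\ell(x)\lesssim\ell_Z(w)$. This proves (6.3).

By Lemma 2, $N'$ is $\kappa(m)$-admissible. The set $\{x\in\Sigma:\pi(x)\in B(w,1)\}$ has bounded volume, by Lemma 12(c). So (6.2), (6.3), Fubini's theorem and Lemma 9 give, for a fixed radius $R'$,
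$$\int_{N'}\frac{(F^\#)^2}{\ell}\lesssim\int_Z\Big(\sup_{B(w,R')}|Sf|\Big)^2\frac{dA}{\ell_Z}\lesssim\delta^2.$$

Now fix $\delta=\delta(m)$ so small that Theorem 3 gives a $2$-bilipschitz diffeomorphism from $N'$ to a hyperbolic manifold $N''$. Then $k$ also depends only on $m$.

The negatively curved manifold $N'$ has a compact convex core, so the orbit map $\Gamma\to\hat N$ is a quasi-isometric embedding. Hence $N''$ is convex cocompact. By (E), $N''=M^{X''}$ for some $X''\in\mathcal T$, compatibly with the marking by $\Gamma$.

**Step 4: the new boundary groups are uniformly quasifuchsian.** Fix $i$. By (D), $f^\mu$ extends to a uniformly bilipschitz equivariant map $\Phi$ of $\mathbb H^3$. Identify $\Omega_i^*$ with the plane preserved by the Fuchsian group. Let $p:\mathbb H^3\to\Omega_i^*$ be $\Phi^{-1}$ followed by the nearest point projection to this plane.

Apply $\Phi$ to a surface equidistant from the plane, at a large fixed distance on the side opposite to $\mathbb U$. By the Morse lemma, the image misses the convex hull of $f(\Omega_i^*)$. This gives an equivariant, uniformly Lipschitz map
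$$q:\Omega_i^*\to P_i'\subset\hat N,\qquad p\circ q=\mathrm{id}.$$
The set $J(T(w,s))$ lies in the convex hull of $f(B(w,s+1))$. So the Morse lemma also shows that $p\circ J$ is boundedly close to $\pi$ on $V(s)$.

Define $\hat p:\hat N\to\Omega_i^*$ by
$$\hat p=p\ \text{ on }P_i',\qquad\hat p=\pi_i\ \text{ on }\bigcap_jW_j,\qquad\hat p=w_{ij}\ \text{ on }P_j'\quad(j\ne i).$$
A path of length less than $\eta$ lies either in $\bigcap_jW_j$ or in one of the sets $P_j'\cup\Sigma_j$. In each case $\hat p$ varies by a bounded amount along it:

* on $\bigcap_jW_j$, because $\pi_i$ has bounded derivative;
* on $P_i'\cup\Sigma_i$, by the preceding paragraph;
* on $P_j'\cup\Sigma_j$ with $j\ne i$, because $\Sigma_j\subset T_i(w_{ij},r_0)$ by Lemma 12(d).

So $\hat p$ is a coarsely Lipschitz left inverse of $q$. Hence $q$ gives an equivariant quasi-isometric embedding of the hyperbolic plane $\Omega_i^*$ into the universal cover of $N''$, with constants depending only on $m$.

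Its boundary map is uniformly quasi-Möbius, so its image is a uniform quasicircle. Composing with the inverse Riemann maps of the two complementary domains gives uniformly quasisymmetric conjugacies of Fuchsian groups. By (D), the corresponding components of $X''$ and of $\sigma_M(X'')$ are both boundedly close to $\Omega_i^*/H_i$. ∎

**Proof of Theorem 1 for bounded $d$.** Let $Z=\sigma_M(X)$, and take $X''$ from Proposition 13. Since $\sigma_M(Y)=Y$, Proposition 8 gives
$$d_{\mathcal T}(X'',Y)\le2K+d_{\mathcal T}(\sigma_M(X''),Y)\le2K+c\,d_{\mathcal T}(X'',Y).$$
Therefore
$$d_{\mathcal T}(Z,Y)\le K+\frac{2K}{1-c}.$$
This proves Theorem 1 for $d$ in any bounded interval. ∎

## 7. Deep collars

It remains to treat $d$ larger than a constant depending on $m$. The manifold $M^Y$ contains $Y\times(-\infty,d]$, with metric $dt^2+\cosh^2t\,g_Y$.

Let $Q$ be the quasifuchsian manifold with conformal boundaries $X$ and $Y$, taken componentwise. Let $\varphi$ be its Schwarzian on $Y$. Epstein's coordinates [KM, §2] identify a neighbourhood of the $Y$-end of $Q$ with $Y\times[1,\infty)$, with metric
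$$dt^2+\cosh^2t\;g_Y(B_t\,\cdot\,,B_t\,\cdot\,),\qquad B_t=\mathrm{id}+\frac{\hat\varphi}{e^t\cosh t}.$$
Here $\hat\varphi$ is a symmetric endomorphism depending real-linearly on $\varphi$, with eigenvalues $\pm|\varphi|$, and $|\varphi|\le3/2$.

As in [KM], glue the $X$-side of $Q$ to the inner part of $M^Y$, interpolating the metrics on $Y\times[d-3,d-2]$. Call the result $N'$. Cauchy's estimates in the universal cover give
$$|F(w,t)|\lesssim e^{-2d}\sup_{B(w,1)}|\varphi|.$$
Comparison with the Fuchsian metric gives
$$v(w,t)\asymp\ell(w,t)\asymp\min(1,e^t\ell_Y(w))\qquad(2\le t\le d-1),\tag{7.1}$$
in each of $M^Y$, $Q$ and $N'$. So $N'$ is uniformly admissible, by Lemma 2. Lemma 9 gives
$$\varepsilon^2=\int_{N'}(F^\#)^2/\ell\lesssim e^{-4d}e^{2d}=e^{-2d}.$$
For large $d$, Theorem 3 therefore applies with $\theta=1/d$. It gives a form $\alpha$ and a bilipschitz diffeomorphism $h:N'\to M^{X''}$ for some $X''\in\mathcal T$.

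**Decay across the collar.** Fix $x\in Y\times[2,6]$. Let $G_\rho$ be the part of the support of $F^\#$ within distance $\rho$ of $x$. The curvature is at least $-1-O(e^{-2d})$, so Bishop–Gromov gives
$$\operatorname{vol}G_\rho\lesssim v(x)e^{2\rho}\qquad(\rho\le4d+1).$$

For larger $\rho$ we use a different bound. By (2.1) and (7.1), each $(w,t)\in G_\rho$ satisfies $\ell_Y(w)\lesssim e^{3\rho/2}v(x)$. The set $\{\ell_Y\le u\}$ has area $O(u)$. Hence
$$\operatorname{vol}G_\rho\lesssim v(x)e^{2d+3\rho/2}.$$

Insert these two bounds into (2.2), summing over integers $\rho$:
$$|\alpha(x)|^2\lesssim d^3e^{-4d}\Big(\sum_{0\le\rho\le4d}e^{2\rho/d}+\sum_{\rho>4d}e^{2d-(1/2-2/d)\rho}\Big)\lesssim d^4e^{-4d}.\tag{7.2}$$

**Reading off the conformal boundaries.** Consider a closed convex surface facing an end of a quasifuchsian manifold, with first fundamental form $\mathrm I$ and shape operator $B$. By normal flow, the conformal boundary of that end is the conformal class of
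$$\mathrm I\big((1+B)\,\cdot\,,(1+B)\,\cdot\,\big).\tag{7.3}$$
See [KM, §4].

Suppose such a surface lies in $N'$ and has principal curvatures in $[1/2,2]$. Suppose also that on its $2$-neighbourhood $N'$ is hyperbolic and $|\alpha|\le\epsilon$, with $\epsilon$ small. Integrating the connection shows that, on each ball of radius $2$ centred on the lifted surface, the lift of $h$ is $O(\epsilon)$-close in $C^1$ to an isometry.

Mollify $h$ near the surface, by averaging against a radial kernel in the hyperboloid model and normalizing. This operation is equivariant and fixes isometries. The mollified map is thus locally $O(\epsilon)$-close to an isometry in $C^3$. So the image surface is still strictly convex, and (7.3) changes by $O(\epsilon)$ in Teichmüller distance.

Apply this first to convex surfaces far out in the $X$-ends. There $\alpha\to0$, because $\alpha^\#\in L^2$ and $v\asymp1$. Hence $X''=X$.

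Now apply it to $Y\times\{4\}$. This surface cuts off product neighbourhoods of the ends of $N'$. Its image therefore lifts to an embedded convex surface in the boundary covers of $M^X$, facing $\sigma_M(X)$. In $Q$ the same surface faces $Y$. By (7.2),
$$d_{\mathcal T}(\sigma_M(X),Y)\lesssim d^2e^{-2d}.$$
This completes the proof of Theorem 1. ∎
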